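\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sk}{\mathcal S_\kappa}
\newcommand{\zd}{z^{\dagger}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[On hyperfiniteness of local algebras]{On hyperfiniteness of local algebras in integrable quantum field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

This paper is about the von Neumann algebras that arise from the Fock
representation of the Zamolodchikov--Faddeev relations
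\begin{equation}\label{ZF}
\begin{split}
z(\theta)z(\theta')&=S(\theta-\theta')\,z(\theta')z(\theta),\\
z(\theta')\zd(\theta)&=S(\theta-\theta')\,\zd(\theta)z(\theta')+\delta(\theta-\theta').
\end{split}
\end{equation}
Here $S$ is a {\it scattering function}: it is bounded and continuous on the
strip $0\le \im\theta\le\pi$, analytic in its interior, and
$$\overline{S(\theta)}=S(\theta)^{-1}=S(-\theta)=S(\theta+i\pi),\qquad \theta\in\R .$$
For $0<\kappa<\pi/2$ let $\Sk$ be the set of scattering functions with
$S(0)=-1$ that extend to bounded analytic functions on
$-\kappa<\im\theta<\pi+\kappa$. The basic examples are the products of an odd
number of factors
\begin{equation}\label{CDD}
\frac{\sinh\theta-ib}{\sinh\theta+ib},\qquad b>\sin\kappa .
\end{equation}
A single factor with $b\le 1$ is the scattering function of the sinh-Gordon
model.

Following a proposal of Schroer \cite{Schroer}, Lechner associated with $S$ a
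wedge algebra $\M_S$ and a Poincar\'e covariant local net $\A_S$ on
two-dimensional Minkowski space (\cite{L03}, \cite{L08}). The following is
known about them.
\begin{itemize}
\item $\M_S$ is a factor of type $\mathrm{III}_1$ (\cite{BL}).
\item If $S\in\Sk$, the vacuum is cyclic for $\A_S(O)$ whenever the double
cone $O$ exceeds a minimal size. The theory describes one kind of massive
particle, is asymptotically complete, and has the factorizing S-matrix given by
$S$ (\cite{L08}, \cite{AL}).
\item If the modular nuclearity condition holds at all distances, then the
wedge and double cone algebras are hyperfinite (\cite{BL}, \cite{L08}). This is
the case for $S=-1$ (\cite{L05}).
\end{itemize}

The local algebras of a quantum field theory are generally expected to be
copies of the hyperfinite $\mathrm{III}_1$ factor, which is unique by
\cite{Connes} and \cite{Haagerup}. Buchholz, D'Antoni and Fredenhagen
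\cite{BDF} derived this universality, up to a center, from assumptions on phase
space and on the scaling limit. For general $S\in\Sk$, however, modular
nuclearity has been established only beyond a minimal distance (see \cite{AL},
which corrects \cite{L08} on this point). So it remained undecided whether the
algebras of these models are hyperfinite. Behind this lies a wider question:
can hyperfiniteness fail in a local vacuum theory with a complete particle
interpretation?

We show that it can, and that in this class of models it generically does.
The factor $\M_S$ is not hyperfinite once the time delay $|S'(0)|$ exceeds a
constant depending only on $\kappa$ (Theorem~\ref{delay}). This applies, for
instance, to all sufficiently large odd powers of the sinh-Gordon scattering
function. Moreover the functions $S$ with hyperfinite $\M_S$ form a nowhere
dense subset of $\Sk$ (Theorem~\ref{generic}). Every model in the class, the
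Ising model included, is turned into a non-hyperfinite one by adding finitely
many resonances of arbitrarily high energy.

In all these theories the algebra of every sufficiently large double cone is a
non-hyperfinite factor of type $\mathrm{III}_1$ (Theorem~\ref{local}). We do
not find the smallest number of factors (\ref{CDD}) for which this happens.

The closest earlier results that we know come from free probability.
Free constructions give non-hyperfinite nets and wedge algebras in \cite{DLR}
and \cite{LTU}, but not local, asymptotically complete theories. The factors
$\M_S$ are twisted Araki--Woods algebras in the sense of \cite{CL}.
Non-injectivity has been proved for $q$-deformed algebras (\cite{Nou},
\cite{KSW}) and for finitely generated twisted ones (\cite{Yang}). These results
need a twist of norm less than one, whereas the twist in (\ref{ZF}) is unitary.
The last step of our argument, in which a sum of $k$ terms is shown to be of
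size both $k$ and $\sqrt k$, is the familiar one for free semicircular systems
and is in the spirit of \cite{Nou}. Rapid oscillation of a scattering phase was
used in \cite{LS} to produce singular inclusions, and in \cite{PT} to obtain
free independence in a limit. Both papers treat exponential phases and
limits of correlation functions. We need an estimate in operator norm, for a
fixed scattering function of the class $\Sk$.

Section 1 contains this estimate and derives from it a numerical condition on
$S$ that is necessary for hyperfiniteness. In Section 2 we exhibit scattering
functions that violate the condition and draw the consequences for local
algebras.

\section{Creation operators and conditional expectations}

We first fix notation, following \cite{L08}. Inner products are linear in the
second variable. Let $\HH_n\subset L^2(\R^n)$ consist of the functions with
$$\Psi(\dots,\theta_j,\theta_{j+1},\dots)=
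S(\theta_{j+1}-\theta_j)\,\Psi(\dots,\theta_{j+1},\theta_j,\dots),$$
let $P_n$ be the orthogonal projection onto $\HH_n$, and put
$\HH=\bigoplus_{n\ge0}\HH_n$, where $\HH_0=\mathbb C\Omega$. For $f\in L^2(\R)$
one defines on vectors of finite particle number
$$\zd(f)\Psi=\sqrt{n+1}\,P_{n+1}(f\otimes\Psi)\quad(\Psi\in\HH_n),\qquad
z(f)=\zd(\bar f)^* .$$
Both operators are linear in $f$.

A kernel $K\in L^2(\R^2)$ defines an integral operator on $L^2(\R)$. Let
$\Gamma(K)$ act on $\HH_n$ as $nP_n(K\otimes1)$. Then $K\mapsto\Gamma(K)|_{\HH_n}$
is continuous, and $\Gamma(g\otimes f)=\zd(g)z(f)$. The second relation in
(\ref{ZF}) means that
\begin{equation}\label{exch}
z(f)\zd(g)=\Big(\int fg\Big)1+\Gamma(K),\qquad
K(\theta,\theta')=g(\theta)S(\theta-\theta')f(\theta').
\end{equation}

Let $H^2$ be the Hardy space of the strip $0<\im\theta<\pi$. For $h\in H^2$ put
$$\phi(h)=\zd(h)+z\big(h(\cdot+i\pi)\big),\qquad
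h^\sharp(\theta)=\overline{h(\bar\theta+i\pi)} .$$
If $h=h^\sharp$, then $\phi(h)$ is essentially self-adjoint, and the {\it wedge
algebra} is
$$\M=\M_S=\{e^{i\phi(h)}:\ h\in H^2,\ h=h^\sharp\}'' .$$
One may equally use the dense set of those $h$ that come from real test functions
supported in the left wedge (see \cite{LL}, \cite{CL}). We shall use the following
facts from \cite{L03} and \cite{BL}. The algebra $\M$ is a factor of type
$\mathrm{III}_1$, and $J\M J=\M'$, where
$$(J\Psi)(\theta_1,\dots,\theta_n)=\overline{\Psi(\theta_n,\dots,\theta_1)} .$$

A von Neumann algebra $\M\subset B(\HH)$ is {\it injective} if there is a
projection $E$ of norm one from $B(\HH)$ onto $\M$. Such a projection is
completely positive. For factors on separable Hilbert spaces, injectivity is
equivalent to hyperfiniteness (\cite{Connes}).

From now on $S\in\Sk$. By the three lines theorem $|S|\le1$ on the strip
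$0\le\im\theta\le\pi$. The letter $C$ denotes positive absolute constants, which
may change from line to line. In particular they do not depend on $S$ or $\kappa$.

\subsection{Boundedness of creation operators}

We call a number $r$ {\it admissible} for $S$ if $0<r\le1$, $r<\kappa$, and
$$|S(\zeta)+1|\le 1/2\quad\text{for all complex $\zeta$ with }|\zeta|\le r .$$
Admissible numbers exist because $S(0)=-1$. For a measurable function $f$ on $\R$
set
$$\|f\|_*=\sum_{j\in\mathbb Z}\ \sup_{j\le\theta\le j+1}|f(\theta)| .$$

\begin{lemma}\label{bounded}
Let $r$ be admissible and $\|f\|_*<\infty$. Then $\zd(f)$ and $z(f)$ are bounded,
with norms at most $3r^{-1/2}\|f\|_*$.
\end{lemma}

{\bf Proof.} Let $I$ be an interval of length at most $r/2$, with midpoint
$\theta_0$. The function $p(\theta)=4(\theta-\theta_0)/r$ satisfies $|p|\le1$ on
$I$. By Cauchy's estimates $S(\zeta)+1=\sum_{l\ge1}c_l\zeta^l$ with
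$|c_l|\le r^{-l}/2$. Expanding the powers of
$\theta-\theta'=\frac r4(p(\theta)-p(\theta'))$, we obtain on $I\times I$
$$S(\theta-\theta')+1=\sum_{a,b\ge0}d_{ab}\,p(\theta)^ap(\theta')^b,\qquad
\sum_{a,b}|d_{ab}|\le\sum_{l\ge1}|c_l|\Big(\frac r2\Big)^l\le\frac12 .$$

Let $m_n$ be the supremum of $\|\zd(f)|_{\HH_n}\|$ over unit vectors
$f\in L^2(I)$. It is finite, and $m_0=1$. For $n\ge1$ and $f\in L^2(I)$ we have
$\|z(f)|_{\HH_n}\|\le m_{n-1}\|f\|_2$. If $f\in L^2(I)$ and $\Psi\in\HH_n$ are
unit vectors, then (\ref{exch}) gives
\begin{align*}
\|\zd(f)\Psi\|^2+\|z(\bar f)\Psi\|^2
&=1+\sum_{a,b}d_{ab}\,\big\langle z(p^a\bar f)\Psi,\,z(p^b\bar f)\Psi\big\rangle\\
&\le 1+\tfrac12m_{n-1}^2 .
\end{align*}
By induction $m_n^2\le2$ for all $n$. Thus $\|\zd(f)\|\le\sqrt2\,\|f\|_2$ for
$f\in L^2(I)$.

Now divide $[j,j+1]$ into $N=\lceil 2/r\rceil\le3/r$ equal intervals. The
triangle inequality gives
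$$\|\zd(f1_{[j,j+1]})\|\le\sqrt{2N}\sup_{[j,j+1]}|f| .$$
Summing over $j$ proves the bound for $\zd(f)$, and taking adjoints proves it for
$z(f)$. \qed

\begin{cor}\label{inM}
If $h\in H^2$ and both $\|h\|_*$ and $\|h(\cdot+i\pi)\|_*$ are finite, then
$\phi(h)\in\M$.
\end{cor}

{\bf Proof.} Write $h=h_1+ih_2$ with $h_1=(h+h^\sharp)/2$ and
$h_2=(h-h^\sharp)/2i$. Then $h_j=h_j^\sharp$. By Lemma~\ref{bounded} the operators
$\phi(h_j)$ are bounded and self-adjoint. The unitary groups that they generate
lie in $\M$, so $\phi(h_j)\in\M$. \qed

\subsection{Distance to the wedge algebra}

We work with the wave packets
$$g(\theta)=e^{-(\theta-i\pi/2)^2},\qquad g_t(\theta)=g(\theta-t),\qquad
a_t=\zd(g_t)\qquad(t\in\R).$$
Since $g_t(\theta+i\pi)=\overline{g_t(\theta)}$ for real $\theta$,
Corollary~\ref{inM} shows that
\begin{equation}\label{realpart}
a_t+a_t^*=\phi(g_t)\in\M .
\end{equation}
The products $a_s^*a_t$ turn out to be close to $\M$ when $S$ is small inside the
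strip. For $0<y\le\pi/2$ and $d\in\R$ we measure the size of $S$ by
$$\varepsilon_y(d)=\int_\R e^{-x^2/4}\,|S(d+x+iy)|\,dx .$$
Distances below are taken in operator norm.

\begin{prop}\label{key}
Let $r$ be admissible and $0<y\le\pi/2$. Then for all $s,t\in\R$
$$\dist(a_s^*a_t,\M)\le\frac Cr\,\min\Big\{1,\frac{\varepsilon_y(t-s)}y\Big\}.$$
\end{prop}

{\bf Proof.} Lemma~\ref{bounded} gives $\|a_s^*a_t\|\le C/r$, so only the second
bound needs proof. Put
$$\gamma_{t,u}(\theta)=e^{-(\theta-t)^2/2+iu(\theta-t)},\qquad
b_{t,u}=\zd(\gamma_{t,u})\qquad(u\in\R).$$
For real $\theta$ we have
$|\gamma_{t,u}(\theta+i\pi)|=e^{\pi^2/2}e^{-\pi u}|\gamma_{t,u}(\theta)|$.
By Lemma~\ref{bounded} and Corollary~\ref{inM}, the map $u\mapsto b_{t,u}$ is norm
continuous, $\phi(\gamma_{t,u})\in\M$, and
$$\|b_{t,u}\|\le Cr^{-1/2},\qquad
\|b_{t,u}-\phi(\gamma_{t,u})\|\le Cr^{-1/2}e^{-\pi u}.$$
Write $u\wedge v=\min\{u,v\}$. If $u\wedge v\ge0$, compare $b_{t,u}b_{s,v}^*$ with
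$\phi(\gamma_{t,u})\phi(\gamma_{s,v})^*$. Otherwise compare it with $0$. This yields
\begin{equation}\label{bb}
\dist(b_{t,u}b_{s,v}^*,\M)\le\frac Cr\,\min\{1,e^{-\pi(u\wedge v)}\}.
\end{equation}

Next we expand $a_s^*a_t$ in these products. By (\ref{exch}),
$$a_s^*a_t=\langle g_s,g_t\rangle1+\Gamma(K),\qquad
K(\theta,\theta')=g_t(\theta)S(\theta-\theta')\overline{g_s(\theta')} .$$
Let $q(x)=\exp(-x^2/2+i\pi x+\pi^2/4)$, so that $g(x)=e^{-x^2/2}q(x)$, and let
$$L(x,x')=q(x)\,q(-x')\,S(x-x'+t-s).$$
Then
$$K(\theta,\theta')=e^{-(\theta-t)^2/2}\,e^{-(\theta'-s)^2/2}\,L(\theta-t,\theta'-s).$$
All derivatives of $S$ are bounded on $\R$, because $S$ is bounded and analytic
in a strip around $\R$. Hence $L$ is a Schwartz function, and
$$\widehat L(u,v)=\frac1{4\pi^2}\iint L(x,x')\,e^{-iux+ivx'}\,dx\,dx'$$
is integrable. Fourier inversion gives
$K=\iint\widehat L(u,v)\,\gamma_{t,u}\otimes\overline{\gamma_{s,v}}\,du\,dv$
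in $L^2(\R^2)$. Therefore
\begin{equation}\label{expansion}
a_s^*a_t=\langle g_s,g_t\rangle1+\iint\widehat L(u,v)\,b_{t,u}b_{s,v}^*\,du\,dv .
\end{equation}
The identity holds on each $\HH_n$, and the integral converges in operator norm.

It remains to estimate $\widehat L$. For $|w|\le3$ move the contours to
$\im x=y+w$ and $\im x'=w$. To justify this, take $x-x'$ and $x'$ as the
variables. The integrand is entire in $x'$, it is analytic for
$0<\im(x-x')<\pi$, and it has Gaussian decay. On the new contours the factors
$q$ are bounded by $Ce^{-(\re x)^2/2}$ and $Ce^{-(\re x')^2/2}$. So
\begin{align*}
|\widehat L(u,v)|&\le Ce^{yu+w(u-v)}\iint_{\R^2} e^{-(x^2+x'^2)/2}\,
|S(x-x'+t-s+iy)|\,dx\,dx'\\
&=C\sqrt\pi\,e^{yu+w(u-v)}\,\varepsilon_y(t-s).
\end{align*}
Take $w=1$ if $u\le v$, and $w=-y-1$ if $u>v$. In both cases
\begin{equation}\label{Lhat}
|\widehat L(u,v)|\le C\,\varepsilon_y(t-s)\,e^{y(u\wedge v)-|u-v|}.
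\end{equation}
Finally,
$$\iint e^{y(u\wedge v)-|u-v|}\min\{1,e^{-\pi(u\wedge v)}\}\,du\,dv
=\frac2y+\frac2{\pi-y}\le\frac4y .$$
Combining this with (\ref{bb}), (\ref{expansion}) and (\ref{Lhat}) finishes the
proof. \qed

\subsection{A necessary condition for hyperfiniteness}

\begin{theorem}\label{criterion}
There is an absolute constant $c>0$ with the following property. Let $S\in\Sk$,
let $r$ be admissible, let $0<y\le\pi/2$, and let $t_1,\dots,t_k$ be real numbers
with $|t_i-t_j|\ge1$ for $i\ne j$. If $\M_S$ is hyperfinite, then
\begin{equation}\label{crit}
\frac1k+\frac1{rk^2}\sum_{i,j=1}^k
\min\Big\{1,\frac{\varepsilon_y(t_j-t_i)}y\Big\}\ \ge\ c .
\end{equation}
\end{theorem}

{\bf Proof.} Let $E:B(\HH)\to\M$ be a projection of norm one. Abbreviate
$g_j=g_{t_j}$ and $a_j=a_{t_j}$, and put $Y_j=E(a_j)$. We estimate the norm of
the vector
$$\xi=\sum_{j=1}^kY_j\,\bar g_j$$
from both sides. Here $\bar g_j$ is regarded as an element of $\HH_1$.

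By (\ref{realpart}) we have $Y_j+Y_j^*=\phi(g_j)$. The operator
$\phi_j'=J\phi(g_j)J$ is self-adjoint, lies in $\M'$, and satisfies
$\phi_j'\Omega=\bar g_j$. Since it commutes with $Y_j$,
\begin{align*}
2\re\langle\Omega,Y_j\bar g_j\rangle
&=\langle\Omega,(Y_j+Y_j^*)\phi_j'\Omega\rangle
=\langle g_j,\bar g_j\rangle\\
&=\int_\R e^{-2(\theta+i\pi/2)^2}d\theta=\sqrt{\pi/2}.
\end{align*}
Summing over $j$, we find
\begin{equation}\label{lower}
\|\xi\|^2\ge|\langle\Omega,\xi\rangle|^2\ge\frac\pi8\,k^2 .
\end{equation}

For the upper bound we use two properties of $E$. By complete positivity, the
operator matrix $[E(a_i^*a_j)]$ dominates $[Y_i^*Y_j]$. Also
$\|E(X)-X\|\le2\dist(X,\M)$ for every $X\in B(\HH)$, because $E$ is a contraction
that fixes $\M$. Hence
\begin{align*}
\|\xi\|^2&\le\sum_{i,j}\langle\bar g_i,E(a_i^*a_j)\bar g_j\rangle\\
&\le\Big\|\sum_ja_j\bar g_j\Big\|^2+2\|g\|_2^2\sum_{i,j}\dist(a_i^*a_j,\M).
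\end{align*}
We have $|\langle g_i,g_j\rangle|\le Ce^{-(t_i-t_j)^2/2}$, and the points $t_j$
are separated. So the first term is
$$2\Big\|P_2\sum_jg_j\otimes\bar g_j\Big\|^2
\le2\sum_{i,j}|\langle g_i,g_j\rangle|^2\le Ck .$$
The second term is estimated by Proposition~\ref{key}. Comparing with
(\ref{lower}) and dividing by $k^2$ gives (\ref{crit}). \qed

\section{Models with non-hyperfinite algebras}

Throughout this section $c$ is the constant from Theorem~\ref{criterion}.

\subsection{Scattering functions with large time delay}

Put $\tau(S)=|S'(0)|$. This is the derivative of the scattering phase at
threshold, and it governs the time delay in slow collisions. A large value of
$\tau(S)$ forces admissible numbers to be small, but it also makes $S$ small
inside the strip. The next lemma shows that the second effect is much the stronger.

\begin{lemma}\label{harnack}
Let $S\in\Sk$ and $\tau=\tau(S)\ge1/(5\kappa)$. Then

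a) the number $r=1/(10\tau)$ is admissible;

b) $\displaystyle |S(x+i\kappa/2)|\le
\exp\Big(-\frac{\kappa\tau}{16\pi}\,e^{-\pi|x|/\kappa}\Big)$ for all $x\in\R$.
\end{lemma}

{\bf Proof.} The identity $S(\zeta)S(-\zeta)=1$ extends to the strip
$|\im\zeta|<\kappa$, so $S$ has no zeros there. Write $S=-e^{i\psi}$ with $\psi$
analytic on this strip and $\psi(0)=0$. Then $\psi$ is real on $\R$. Since $S$ is
not constant, $\im\psi=-\log|S|$ is positive in the upper half of the strip. By
reflection it is negative in the lower half. In particular $\psi'(0)=\tau$.

The map $w=\tanh(\pi\zeta/4\kappa)$ sends the strip conformally onto the unit
disc and preserves the sign of the imaginary part. As a function of $w$, $\psi$
is therefore typically real. By Rogosinski's theorem (\cite{Duren}, Section 2.6),
the function $(1-w^2)\psi/w$ has positive real part and real Taylor coefficients.
The Herglotz formula then gives a probability measure $\mu$ on $[-1,1]$ with
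$$\psi(\zeta)=\frac{4\kappa\tau}\pi\int_{-1}^1\frac{w\,d\mu(s)}{1-2sw+w^2}.$$
Note that
$$(1-|w|)^2\le|1-2sw+w^2|\le4,\qquad
\im\frac w{1-2sw+w^2}=\frac{(1-|w|^2)\im w}{|1-2sw+w^2|^2}.$$

If $|\zeta|\le\kappa/2$, then $|w|\le\tan(\pi|\zeta|/4\kappa)$. This is less than
$0.42$ and at most $1.06\,\pi|\zeta|/4\kappa$. Hence $|\psi(\zeta)|\le4\tau|\zeta|$.
By assumption $r\le\kappa/2<1$, and for $|\zeta|\le r$ we get
$|S(\zeta)+1|\le e^{0.4}-1<1/2$. This proves a).

If $\zeta=x+i\kappa/2$, then
$$(1-|w|^2)\im w=\Big(\cosh\frac{\pi x}{2\kappa}+\frac1{\sqrt2}\Big)^{-2}
\ge\frac14\,e^{-\pi|x|/\kappa}.$$
Thus $\im\psi(\zeta)\ge\frac{\kappa\tau}{16\pi}e^{-\pi|x|/\kappa}$, which is b). \qed

\begin{theorem}\label{delay}
For every $\kappa\in(0,\pi/2)$ there is $\tau_\kappa<\infty$ such that $\M_S$ is
not hyperfinite whenever $S\in\Sk$ and $|S'(0)|\ge\tau_\kappa$.
\end{theorem}

{\bf Proof.} Fix an integer $k>2/c$, and take $t_j=j$ and $y=\kappa/2$. Let
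$\tau=\tau(S)\ge1/(5\kappa)$ and $r=1/(10\tau)$. We apply Lemma~\ref{harnack}
together with the inequality $e^{-v}\le v^{-2}$, valid for $v>0$. For $|d|\le k$
we obtain
$$\varepsilon_y(d)\le\Big(\frac{16\pi}{\kappa\tau}\Big)^2
\int_\R e^{-x^2/4}\,e^{2\pi(|x|+k)/\kappa}\,dx=\frac{D_\kappa}{\tau^2},$$
where $D_\kappa<\infty$ depends only on $\kappa$. The left-hand side of
(\ref{crit}) is therefore at most
$$\frac1k+\frac{D_\kappa}{ry\tau^2}<\frac c2+\frac{20D_\kappa}{\kappa\tau}.$$
For $\tau\ge40D_\kappa/(c\kappa)$ this is less than $c$, and
Theorem~\ref{criterion} shows that $\M_S$ is not hyperfinite. \qed

\begin{cor}\label{powers}
Let $0<b_-\le b_+$. There is $n_0$ such that $\M_S$ is not hyperfinite for
$$S(\theta)=\prod_{j=1}^n\frac{\sinh\theta-ib_j}{\sinh\theta+ib_j}$$
whenever $n\ge n_0$ is odd and $b_1,\dots,b_n\in[b_-,b_+]$.
\end{cor}

{\bf Proof.} Choose $\kappa$ with $\sin\kappa<b_-$. Then $S\in\Sk$, and
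$\tau(S)=\sum_j2/b_j\ge2n/b_+$. Now apply Theorem~\ref{delay}. \qed

\subsection{Generic scattering functions}

We give $\Sk$ the topology of uniform convergence on compact subsets of the strip
$-\kappa<\im\theta<\pi+\kappa$. For $a>0$ let
$$B_a(\theta)=\frac{\sinh\theta-i\cosh a}{\sinh\theta+i\cosh a}.$$
This element of $\Sk$ vanishes at $\pm a+i\pi/2$ and describes a resonance at
relative rapidity $a$. As $a\to\infty$, $B_a\to-1$ uniformly on compact sets. For
real $x$,
\begin{equation}\label{tanh}
B_a(x+i\pi/2)=\tanh\frac{x-a}2\,\tanh\frac{x+a}2 .
\end{equation}

\begin{theorem}\label{generic}
The set of all $S\in\Sk$ for which $\M_S$ is hyperfinite is nowhere dense in
$\Sk$. Moreover, for every $S_0\in\Sk$ there are an integer $k$ and an even
integer $n$ such that the wedge algebra of
$$S_\Theta=S_0\prod_{l=1}^{k-1}B_{l\Theta}^{\,n}$$
is not hyperfinite for all sufficiently large $\Theta$.
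\end{theorem}

{\bf Proof.} Let $\mathcal U$ be the set of $S\in\Sk$ for which one can choose
$r,y,k,t_1,\dots,t_k$ as in Theorem~\ref{criterion} so that
$\max_{|\zeta|\le r}|S(\zeta)+1|<1/2$ and the left-hand side of (\ref{crit}) is
less than $c$. By that theorem, $\M_S$ is not hyperfinite for $S\in\mathcal U$.
Each $\varepsilon_y(d)$ depends continuously on $S$, since $|S|\le1$ on the line
$\im\theta=y$. Hence $\mathcal U$ is open.

For even $n$ we have $S_\Theta\in\Sk$, and $S_\Theta\to S_0$ as $\Theta\to\infty$.
So both assertions follow if we find $k$ and $n$ such that $S_\Theta\in\mathcal U$
for all large $\Theta$.

Choose $0<r<\min\{1,\kappa\}$ so that $|S_0(\zeta)+1|\le1/4$ for $|\zeta|\le r$.
Next choose $k$ with $1/k+1/(rk)<c/2$. Then choose an even $n$ with
$$\eta_n:=\int_\R e^{-x^2/4}\,|\tanh(x/2)|^n\,dx<\frac{cr}2 ,$$
which is possible by dominated convergence.

For all large $\Theta\ge1$ we have $\max_{|\zeta|\le r}|S_\Theta(\zeta)+1|<1/2$.
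Take $y=\pi/2$ and $t_j=j\Theta$. If $i\ne j$, then $t_j-t_i=\pm l\Theta$ with
$1\le l\le k-1$. All factors of $S_\Theta$ have modulus at most one on the line
$\im\theta=\pi/2$. So (\ref{tanh}), applied to the factor $B_{l\Theta}^{\,n}$,
gives $\varepsilon_y(t_j-t_i)\le\eta_n$ for $S_\Theta$. Each of the $k$ diagonal
terms of the sum in (\ref{crit}) is at most $1$. Thus the left-hand side of
(\ref{crit}) is at most
$$\frac1k+\frac1{rk}+\frac{\eta_n}r<c ,$$
and $S_\Theta\in\mathcal U$. \qed

\subsection{Local algebras}

Fix a mass $m>0$. The translation $U(x)$, $x\in\R^2$, acts on $\HH_n$ as
multiplication by $\exp\big(i\sum_jp(\theta_j)\cdot x\big)$, where
$p(\theta)=m(\cosh\theta,\sinh\theta)$ and the dot is the Minkowski product. Let
$W=\{x:x^1<-|x^0|\}$ and $\M(x)=U(x)\M U(x)^*$. If $x'-x\in W$, then
$\M(x')\subset\M(x)$. The double cone $O=(W+x)\cap(-W+x')$ is assigned the algebra
$$\A_S(O)=\M(x)\cap\M(x')' .$$
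The {\it width} of $O$ is the spacelike distance between $x$ and $x'$.

We use the existence theorem of \cite{L08} in the form given in \cite{AL}. For
$S\in\Sk$ there is $s_S<\infty$ such that, for every double cone $O$ of width
greater than $s_S$, the following hold:
\begin{itemize}
\item the inclusion $\M(x')\subset\M(x)$ is split, that is, it has an intermediate
type I factor;
\item $\Omega$ is cyclic for $\A_S(O)$.
\end{itemize}
In addition, the incoming and the outgoing Haag--Ruelle scattering states of $\A_S$
are each total in $\HH$, and the S-matrix is the factorizing one determined by $S$.

\begin{theorem}\label{local}
Let $S\in\Sk$ be such that $\M_S$ is not hyperfinite, for example any of the
functions provided by Theorem~\ref{delay}, Corollary~\ref{powers} or
Theorem~\ref{generic}. Then for every double cone $O$ of width greater than $s_S$,
the algebra $\A_S(O)$ is a non-hyperfinite factor of type $\mathrm{III}_1$.

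In particular, there are local, Poincar\'e covariant, asymptotically complete
vacuum theories in two dimensions, with a single massive particle species, whose
local algebras are not hyperfinite.
\end{theorem}

{\bf Proof.} Choose a type I factor between $\M(x')$ and $\M(x)$. Identify $\HH$
with $\mathcal K_1\otimes\mathcal K_2$ so that this factor becomes
$B(\mathcal K_1)\otimes1$. Then
$$\M(x')=\mathcal P\otimes1,\qquad
\M(x)=B(\mathcal K_1)\,\bar\otimes\,\mathcal Q$$
for some von Neumann algebras $\mathcal P$ on $\mathcal K_1$ and $\mathcal Q$ on
$\mathcal K_2$. Hence $\A_S(O)=\mathcal P'\,\bar\otimes\,\mathcal Q$. Since $\M$ is
a factor of type $\mathrm{III}_1$, so are $\mathcal P'$, $\mathcal Q$ and their
tensor product.

A normal state on $\mathcal P'$ gives, by slicing, a projection of norm one from
$\A_S(O)$ onto $1\otimes\mathcal Q$. If $\A_S(O)$ were injective, then $\mathcal Q$
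would be injective, and so would
$B(\mathcal K_1)\,\bar\otimes\,\mathcal Q\cong\M_S$. This contradicts the
hypothesis. The last assertion follows from Corollary~\ref{powers} and the
existence theorem quoted above. \qed

\subsection{Concluding remarks}
We end with two consequences and with what our method leaves open.

\medskip

1) Independence of complementary wedges.

\noindent A factor $\M$ is injective if and only if the product map on
$\M\odot\M'$ is continuous for the minimal tensor norm (\cite{EL}, \cite{Connes}).
Since $\Omega$ is cyclic for $\M$, in our examples the vacuum state
$X\otimes X'\mapsto\langle\Omega,XX'\Omega\rangle$ is unbounded for that norm. It is
therefore not a pointwise limit of normal states of the two algebras acting
separately on $\HH\otimes\HH$.

\medskip

2) The split property.

\noindent Suppose that all inclusions $\M(x')\subset\M(x)$ with $x'-x\in W$ are
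split, and fix $x\in W$. The algebras $\M(x/n)$ increase and generate $\M$. Type I
factors placed between consecutive ones then show that $\M$ is hyperfinite. So in
our examples the number $s_S$ cannot be replaced by zero. They also show that the
split property at large distances does not imply hyperfiniteness, even in the
presence of asymptotic completeness.

\medskip

3) The exact threshold.

\noindent The constants in Section 2 are far from optimal. The thermodynamic Bethe
ansatz predicts a Hagedorn temperature as soon as two factors (\ref{CDD}) are
present (\cite{CFLNZ}). This suggests the following question, which we have not
answered.

\begin{question}
Let $S\in\Sk$ be, up to sign, a product of at least two factors {\rm(\ref{CDD})}.
Is $\M_S$ necessarily non-hyperfinite?
\end{question}

4) The hypothesis $S(0)=-1$ is essential in Lemma~\ref{bounded}, as the free Bose
field shows, and we make no claim for $S(0)=1$. Nor do we say anything about the
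algebras of double cones of width at most $s_S$.

\end{document}
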